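\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newcommand{\C}{{\mathbb C}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\renewcommand{\P}{{\mathbb P}}
\newcommand{\bG}{{\mathbb G}}
\newcommand{\sG}{{\mathcal G}}
\newcommand{\sN}{{\mathcal N}}
\newcommand{\sO}{{\mathcal O}}
\newcommand{\sR}{{\mathcal R}}
\newcommand{\kk}{{\mathbf k}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\begin{document}

\title{The Galois Group of a Feynman Graph}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The differential Galois group of the dimensionally regularized integrals of an arbitrary Feynman graph with generic masses and momenta is shown to be as large as contraction of edges and factorization of graphs allow. As a consequence, the master integrals of $2$-connected graphs are algebraically independent.
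\end{abstract}

\keywords{Feynman integral; Symanzik hypersurface; monodromy; differential Galois group; algebraic independence}
\subjclass[2020]{81Q30; 14D05; 12H05; 32S40}

\maketitle

\section{Introduction}

Anyone stuck with a Feynman integral hopes to trade it for integrals already paid for. Two trades are always available. One can integrate by parts, which leaves finitely many master integrals of the graph and its contractions, and one can factor the integral when the graph has a cut vertex. We will show that for generic parameters there is no third trade, whatever the graph and the number of loops.

The question belongs to the study of the motives of Symanzik hypersurfaces. Bloch~\cite{Bl} found an elliptic curve in the cubic fivefold of the double box. He asked what happens for other two-loop graphs with generic parameters, and pointed to the Picard--Fuchs equation as a possible way in. Planar two-loop graphs have since been treated in~\cite{DHV}, and two-loop leading singularities are surveyed in~\cite{Ba}. A Galois theory of Feynman motives is set up in~\cite{Br}, and the one-loop case is worked out in~\cite{Mo}. We take the Picard--Fuchs route, with the dimension $D$ generic as it is in dimensional regularization, and ask for the Zariski closure of the monodromy. The problem of finding the monodromy of a general graph goes back to Regge~\cite{R}. With complex powers of the propagators, he and his collaborators solved it for the multi-loop sunset graphs, the one-loop graphs and the necklaces~\cite{PRSW1,PRSW2,RSW}. Further examples are computed in~\cite{LP2}. For the sunsets, irreducibility is studied in~\cite{BFG}, and the Galois group of the related Lauricella system in~\cite{GK}. We know of no earlier determination of the group for all graphs.

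Let $G$ be a connected graph with edge set $E$. We assume it has no bridges, since a bridge only contributes a rational factor. Each edge has a variable squared mass $z_e$, and each vertex has a momentum $p_v$, with $\sum p_v=0$. Let $P$ be the Gram matrix of the momenta at all vertices but one. \emph{Generic} will mean that $D$ and the entries of $P$ on and above the diagonal are algebraically independent over~$\Q$. With $U$ the first Symanzik polynomial and $U\varphi$ the massless second one (see Appendix~\ref{app}), the Feynman integrals are
\begin{equation}\label{I}
I_G(\nu)=\int_{x_e>0}\ \prod_e\frac{x_e^{\nu_e-1}}{\Gamma(\nu_e)}\ U^{-D/2}e^{-\varphi-z\cdot x}\,dx,\qquad \nu\in\Z^E .
\end{equation}
Whenever we evaluate them, $P$ is taken real and positive definite and the $z_e$ positive.

Write $K=\C(z_e:e\in E)$. For $A\subset E$ let $G_A$ be the graph obtained by contracting all edges outside $A$. We call $A$ \emph{$2$-connected} if $G_A$ is, that is, if $A\ne\emptyset$ and any two edges of $G_A$ lie on a common cycle. A single self-loop counts. The integrands of $G_A$ modulo integration by parts form a $K$-vector space $H_A$, of finite dimension $n_A$, with a connection in the masses (Section~\ref{fourier}). These spaces come with two kinds of horizontal maps:
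\begin{equation}\label{maps}
H_{A-e}\hookrightarrow H_A\quad(e\text{ not a self-loop of }G_A),\qquad\qquad H_A\cong\bigotimes_i H_{A_i},
\end{equation}
where the $A_i$ are the $2$-connected blocks of $G_A$. Let $H_A^-\subset H_A$ be the sum of the $H_{A-e}$. The quotient $V_A=H_A/H_A^-$ is the \emph{maximal cut}. Its dimension $r_A$ is the number of master integrals proper to $G_A$. We will see that $V_A$ is the twisted middle cohomology of the complement of the two Symanzik hypersurfaces.

Let $\sG$ be the differential Galois group of $\bigoplus H_A$ over $K$. The connections have regular singularities, so $\sG$ is also the Zariski closure of the monodromy group. It lies in the group $\bG$ of all families $(g_A)$, where $g_A$ is a linear automorphism of the space of local horizontal sections of $H_A$, which are compatible with the maps~\eqref{maps}.

\begin{thm}\label{main}
For every $G$, with generic $D$ and $P$, we have $\sG=\bG$. This group is connected of dimension $\sum r_An_A$, the sum being over the $2$-connected $A$. For each such $A$ the Galois group of the maximal cut $V_A$ is $\GL(r_A)$.
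\end{thm}

\begin{cor}\label{indep}
For each $2$-connected $A$ choose $r_A$ integrals $I_{G_A}(\nu)$ whose integrands form a basis of $V_A$. These $\sum r_A$ functions are algebraically independent over $K$. The $K$-algebra generated by all the integrals of all the contractions of $G$ is the polynomial ring on them.
\end{cor}

For example, the two-loop sunset has $r_E=4$ and $n_E=7$, and its other $2$-connected sets are the three single edges. The group has dimension $31$, and the four master integrals together with the three tadpoles satisfy no algebraic relation. There is no conflict with the known quadratic relations among maximal cuts~\cite{DPSS}, which involve two different values of $D$.

The heart of the matter is the assertion about $V_A$. We prove it in three steps.
\begin{enumerate}
\item[\textit{Step} 1.] A Fourier transform in the masses shows that $V_A$ is irreducible. Its dimension is the number of critical points of $\log U+\varphi+z\cdot x$.
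\item[\textit{Step} 2.] Stationary phase as $D\to\infty$ puts a maximal torus of $\GL(r_A)$ inside the Galois group. The identity component then splits $V_A$ into summands, which partition the critical points.
\item[\textit{Step} 3.] Two critical points which collide belong to the same summand, because the asymptotic series of the Airy function does not terminate. An induction on ear decompositions shows that collisions connect all the critical points. This is Theorem~\ref{connected} below.
\end{enumerate}
Several of the tools are borrowed. Proving irreducibility by Fourier transform is a method of Katz~\cite{Ka}, recently applied to equal-mass sunsets in~\cite{MV}. Our module of integrands is modelled on~\cite{BBKP}. Counting master integrals by critical points is due to Lee and Pomeransky~\cite{LP}. The torus of Step 2 is an analogue of Ramis's exponential torus~\cite{PS}.

In Section~\ref{special} we deduce that the Zariski closure of the monodromy of the maximal cut contains $\SL(r_A)$ for all but finitely many $D$ modulo $2$. This covers almost all rational $D$, where the maximal cut is a motive in the usual sense. We make no claim for any particular integer $D$, which is the case considered in~\cite{Bl}. It would also be interesting to treat momenta which are constrained, for instance by lying in four dimensions or by vanishing at some vertices. Step 1 remains valid there, but the induction in Step 3 does not.

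\section{Fourier}\label{fourier}

Each $G_A$ is again a bridgeless graph with generic momenta, so we drop the index $A$ when we can. Write $N$ for the number of edges, $L$ for the number of loops, and $s=-D/2$. Define
\[
M=\C[x,1/U]\,U^se^{-\varphi},\qquad \sN=M\otimes_{\C[x]}\Theta .
\]
Here $\Theta$ has a basis $\theta_\nu$, $\nu\in\Z^E$, standing for $\prod (x_e)_+^{\nu_e-1}/\Gamma(\nu_e)$. Thus $x_e\theta_\nu=\nu_e\theta_{\nu+e}$ and $\partial_{x_e}\theta_\nu=\theta_{\nu-e}$. Both $M$ and $\sN$ are holonomic modules over the Weyl algebra in $x$. We make them modules over the Weyl algebra in $z$ by the Fourier transform $z_e=\partial_{x_e}$, $\partial_{z_e}=-x_e$, and put
\[
H=K\otimes_{\C[z]}\sN,\qquad V=K\otimes_{\C[z]}M .
\]
Integration against $e^{-z\cdot x}$, as in~\eqref{I}, defines a solution $\sigma$ of $H$, that is, a horizontal $K$-linear map to germs of meromorphic functions.

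The $\theta_\nu$ with $\nu_e\le0$ span a submodule, made of derivatives of $\delta(x_e)$. By (A2) of the appendix, its tensor product with $M$ is zero if $e$ is a self-loop. Otherwise it is the direct image from $\{x_e=0\}$ of the module $\sN$ of $G/e$. This gives the inclusions in~\eqref{maps}, and (A3) gives the tensor decompositions. The solutions $\sigma$ are compatible with both. If $\sN^-$ is the sum of these submodules, then $\sN/\sN^-=M$. Iterating, $\sN$ has a filtration whose graded pieces are the direct images of the modules $M$ of the graphs $G/\gamma$, with $\gamma$ a forest. In particular $H$ is an iterated extension of tensor products of the $V_A$ with $A$ $2$-connected.

\begin{prop}\label{simple}
For arbitrary momenta, and $s$ transcendental over $\Q(P)$, the module $M$ is simple. Hence $V$ is irreducible or zero.
\end{prop}
\begin{proof}
Over $\{U\ne0\}$ the module $M$ is a connection of rank one, so a non-zero submodule contains $U^{s+n}e^{-\varphi}$ for all large $n$. Since $\C[x,1/U]e^{-\varphi}$ is holonomic, there is a Bernstein equation
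\[
b(s)\,U^se^{-\varphi}=Q(s,x,\partial_x)\,U^{s+1}e^{-\varphi}
\]
with $0\ne b\in\Q(P)[s]$ \cite{Kas}. No $b(s+n)$ vanishes, so the submodule contains every $U^{s+n}e^{-\varphi}$, $n\in\Z$. Finally, a non-zero subconnection of $V$ meets the image of $M$, and so contains it.
\end{proof}

\begin{prop}\label{top}
No proper subconnection of $H$ maps onto $V$, provided $V\neq0$.
\end{prop}
\begin{proof}
Take a subconnection mapping onto $V$, and let $Q$ be the quotient of $\sN$ by its preimage. The preimage maps onto the simple module $M$. So $Q$ is a quotient of $\sN^-$, and is supported on $\prod x_e=0$. For every $n$, the element $(\prod x_e)^n\theta_{(1,\dots,1)}$ generates $\Theta$. Hence $\Theta$ has no non-zero quotient with such support, on any open set. Over $\{U\ne0\}$, $\sN$ is the twist of $\Theta$ by a connection of rank one, so $Q[1/U]=0$. But the graded pieces of $\sN$ described above are simple, by Proposition~\ref{simple} and Kashiwara's equivalence, and $U$ acts bijectively on each. Therefore $Q=0$.
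\end{proof}

Let $\Psi=U(\varphi+z\cdot x)$ be the massive second Symanzik polynomial, and put
\[
X_z=\P^{N-1}-\{U\Psi=0\},\qquad \rho=U^{L+1}/\Psi^L,\qquad f=\log U+\varphi+z\cdot x .
\]

\begin{prop}\label{rank}
$V$ is the Gau\ss--Manin connection on $H^{N-1}(X_z,\rho^s)$. In particular $V$ and $H$ have regular singularities. The dimension $r$ of $V$ is the number of critical points of $f$ on $\{U\ne0\}$ for general $z$.
\end{prop}
\begin{proof}
By definition $V$ is the top de Rham cohomology of $\{U\ne0\}\subset\mathbb A^N_K$ twisted by $U^se^{-g}$, where $g=\varphi+z\cdot x$. Integrate first along the rays. Locally on $\P^{N-1}-\{U=0\}$ this means taking the kernel and cokernel of $\partial_t$ on $\sO[t^{\pm1}]t^{Ls}e^{-tg}$. The kernel is zero. The cokernel is given by the relations $(n+Ls)t^{n-1}=gt^n$, so it is $\sO[1/g]g^{-Ls}$. As $\rho=U/g^L$, this proves the first assertion. Regularity follows from~\cite{De}.

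Choose a smooth compactification $Y\to\P^{N-1}$ of $\P^{N-1}-\{U=0\}$, with normal crossing boundary, on which $[\varphi:x_1:\dots:x_N]$ is a morphism. For general $z$ the closure of $\{g=0\}$ is the pullback of a general hyperplane. It is smooth and transverse to the boundary strata, and $\rho$ has order $-L$ along it. Along a component of the boundary, normalize so that $\min\operatorname{ord}x_e=0$. Then $\operatorname{ord}U>0$ and $\operatorname{ord}g\le0$, so $\operatorname{ord}\rho>0$.

Thus $\rho$ has non-zero order along every component of $Y-X_z$. Since $s$ is irrational, the twisted cohomology equals the twisted cohomology with compact supports. Since $X_z$ is affine, it is concentrated in degree $N-1$, and has dimension $(-1)^{N-1}\chi(X_z)$. This number is the top Chern class of $\Omega^1_Y(\log(Y-X_z))$. The section $d\log\rho$ has non-zero residues, so it has no zeros on $Y-X_z$, and the Chern class counts its zeros on $X_z$ (compare~\cite{CHKS}). Eliminating $t$ from $f(tx)=L\log t+\log U+tg$ identifies these with the critical points of $f$. They are nondegenerate for general $z$ by Sard's theorem.
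\end{proof}

\section{Critical points}

In this section and the next $G$ is $2$-connected, and $P$ is generic but may be complex. The critical points of $f$ are the fibres of
\[
\zeta\colon\ \Sigma=\{U\ne0\}\longrightarrow\C^E,\qquad \zeta(x)=-\nabla(\log U+\varphi).
\]
A \emph{branch} is a local inverse of $\zeta$. Because $\Sigma$ is irreducible, all branches are conjugate under analytic continuation. The derivative of a critical value with respect to a parameter is the partial derivative of $f$. In particular its gradient in $z$ is the branch $x$ itself.

\begin{lem}\label{logpole}
Let the parameters $z$, or $(z,p)$, approach a general point of a hypersurface $w=0$, where $w$ depends on $z$. For any branch $x$, the critical value has bounded derivative along every vector field tangent to the hypersurface. If $x$ is bounded, it converges to a point of $\Sigma$.
\end{lem}
\begin{proof}
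Euler's identity gives $L+\varphi+z\cdot x=0$ at a critical point, so the critical value is $\log U(x)-L$. The algebraic function $U(x)$ is $w^a$ times a unit which is holomorphic in some $w^{1/m}$ and in the coordinates along the hypersurface. The first assertion follows. If $x$ is bounded then so is the transverse derivative. Hence $a=0$, and $U(x)$ has a non-zero limit.
\end{proof}

Next we look at large $x$. By Lemma~\ref{hessian}, the Hessian of $\varphi$ at a general point $x_0$ has rank $N-1$, with kernel spanned by $x_0$. So the closure $\Delta$ of the image of $-\nabla\varphi$ is an irreducible hypersurface in $\C^E$, the leading Landau variety. Its tangent space at $z_0=-\nabla\varphi(x_0)$ is $x_0^\perp$. Write $x=\hat x/t$, with $\hat x$ in an affine hyperplane through $x_0$ which misses the origin. The inverse function theorem gives the following.

\begin{lem}\label{large}
A holomorphic map of the form
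\[
(\hat x,t)\mapsto z=-\nabla\varphi(\hat x)-t\,\vartheta(\hat x)+O(t^2),\qquad \lambda:=\vartheta(x_0)\cdot x_0\ne0,
\]
is a local isomorphism at $(x_0,0)$, and $x_0\cdot(z-z_0)=-\lambda t+O(|z-z_0|^2)$.
\end{lem}

\begin{prop}\label{landau}
The equation of $\Delta$ involves every $z_e$. At a general point of $\Delta$, exactly one branch is unbounded. In particular $r\ge1$.
\end{prop}
\begin{proof}
The conormal vector $x_0$ has no zero coordinate, which gives the first assertion. If $w$ is the equation of $\Delta$, Lemma~\ref{logpole} says that every branch is a multiple of $\nabla w$ plus a bounded term. So an unbounded branch has $(\hat x,t)\to(x_0,0)$. The map $\zeta$ has the form of Lemma~\ref{large}, with $\vartheta=\nabla\log U$ and $\lambda=L$. Hence there is exactly one such branch.
\end{proof}

\begin{cor}\label{linind}
Let $x^{A,i}\in\overline K{}^A\subset\overline K{}^E$, $1\le i\le r_A$, be the branches for $G_A$. As $A$ runs over the $2$-connected sets, these vectors are linearly independent over $\Q$.
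\end{cor}
\begin{proof}
Given a relation, choose a term $x^{A,i}$ occurring in it with $A$ maximal. Extend the valuation of $\Delta_A$ to $\overline K$ in such a way that $x^{A,i}$ is the one branch for $G_A$ with a pole. Any other $A'$ in the relation omits an edge of $A$. The valuation is then trivial on $\C(z_e:e\in A')$, and so on its algebraic closure. Thus exactly one term has a pole, a contradiction.
\end{proof}

\section{Ears}

A \emph{fold} is a point of $\Sigma$ at which $\zeta$ has local degree $2$. Suppose we are given an equivalence relation on each fibre of $\zeta$ over a dense Zariski open set. Call this \emph{admissible} if it is invariant under analytic continuation and if, near every fold, the two branches which meet there are equivalent.

\begin{thm}\label{connected}
Let $G$ be $2$-connected with generic momenta. An admissible relation has only one class.
\end{thm}

\begin{proof}
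We use induction on $L$. If $L\ge2$ then $G$ has an ear~\cite{W}. This is a path with edges $1,\dots,h$, distinct endpoints $u,v$ and bivalent interior vertices, whose removal leaves a $2$-connected graph $G'$ with $L'=L-1$ loops. Primes will refer to $G'$.

We first choose coordinates adapted to the ear. Let $\Pi$ be the span of the $h-1$ momenta at the interior vertices. It is a nondegenerate subspace, and we write $\parallel$ and $\perp$ for components in $\Pi$ and $\Pi^\perp$. There is a unique choice of momenta $k_1,\dots,k_h\in\Pi$ on the edges of the ear, conserved at the interior vertices, such that
\[
\mu:=k_i^2+z_i
\]
is independent of $i$. Indeed, the differences of these equations are a nondegenerate linear system for $c:=k_1$. We use $(c,\mu)\in\Pi\times\C$ as coordinates in place of $z_1,\dots,z_h$. The $k_i$ are affinely independent, so in place of $x_1,\dots,x_h$ we may use
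\[
\ell=\sum x_i,\qquad \eta=\sum x_ik_i\in\Pi .
\]

A flow on $G$ carries momenta $k_i+q$ along the ear, for some vector $q$. It induces on $G'$ a flow with external momenta $\tilde p+q\delta$. Here $\delta$ is $1$ at $v$, $-1$ at $u$ and $0$ elsewhere, and $\tilde p$ depends on $c$ but not on $\mu$. We have $\tilde p_\perp=p_\perp$ on the vertices of $G'$. The Gram matrix of these vectors is generic and independent of the components in $\Pi$. So for generic $c$ the Gram matrix $\tilde P$ of $\tilde p$ is generic. Expand
\[
\varphi_{G'}(x';\tilde p+q\delta)=\varphi'+2q\cdot\beta+Rq^2 .
\]
The function $R$ and the vector $\beta$ are homogeneous of degree one in $x'$, with denominator $U'$. The ear contributes $\ell(q^2+\mu)+2q\cdot\eta$ to $\varphi+z\cdot x$. Put $\tau=1/(\ell+R)$ and complete the square in $q$. We get $U=U'/\tau$, $q=-\tau(\beta+\eta)$, and
\begin{equation}\label{fear}
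f=f'-\log\tau+\mu(1/\tau-R)-\tau(\beta+\eta)^2 .
\end{equation}
If $L=1$, the same computation with $G'$ a point gives $f=\log\ell+\mu\ell-\eta^2/\ell$. This has just one critical point, which starts the induction.

At a critical point of~\eqref{fear} we have $\eta=-\beta_\parallel$ and $q=-\tau\beta_\perp$. With $b(x')=\beta_\perp^2$, the remaining equations are
\begin{equation}\label{zear}
\mu=-\tau-b\tau^2,\qquad z'=-\nabla(\log U'+\varphi')+\mu\nabla R+\tau\nabla b .
\end{equation}
Thus $(x',\tau,c)$, with $\tau\ne0$, are coordinates on $\Sigma\cap\{U'\ne0\}$, and~\eqref{zear} is the map $\zeta$.

These formulas extend across $\tau=0$. Near $\tau=0$ we can take $(x',\mu,c)$ as coordinates, and for fixed $(\mu,c)$ the map $x'\mapsto z'$ is a deformation of the map $\zeta'$ of $G'$. So near a general point of $\{\mu=0\}$, each branch for $G'$ gives a branch for $G$ with $\tau\to0$. We call these branches \emph{soft}. We call a branch \emph{hard} if it converges to a point of $\Sigma$ as $\mu\to0$.

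\begin{lem}\label{dichotomy}
Near a general point of $\{\mu=0\}$, every branch is soft or hard.
\end{lem}
\begin{proof}[Proof of lemma]
Apply Lemma~\ref{logpole} to three kinds of variation tangent to $\{\mu=0\}$. Varying $z'$ shows that $x'$ is bounded. Varying $c$ shows that $\eta$ is bounded. Adding a vector to $p_v$ and subtracting it from $p_u$ shows that $\beta+Rq$ is bounded. If $\ell$ is also bounded then the branch is bounded, and it is hard by the same lemma.

Suppose instead that $\ell\to\infty$. Since $\ell q=-(\beta+Rq)-\eta$, we get $q\to0$. Now $\tau\nabla b=-2q\cdot\nabla\beta$. So~\eqref{zear} says that $x'$ is a critical point of
\[
\log U'+(\varphi'+2q\cdot\beta-\mu R)+z'\cdot x',
\]
with $q$ and $\mu$ held fixed. This is the function $f$ of $G'$ for the Gram matrix with entries
\[
\tilde P_{ij}+(q\cdot\tilde p_i)\delta_j+\delta_i(q\cdot\tilde p_j)-\mu\,\delta_i\delta_j ,
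\]
which tends to $\tilde P$. Near the generic point $(z',\tilde P)$, the critical points for $G'$ form a finite unramified covering of the space of masses and Gram matrices. Hence $x'$ converges to a critical point for $G'$. In particular $R$ stays bounded, so $\tau\to0$ and the branch is soft.
\end{proof}

\begin{lem}\label{hard}
The function $b$ is not identically zero. The hard branches are permuted transitively by continuation along loops which stay near general points of $\{\mu=0\}$.
\end{lem}
\begin{proof}[Proof of lemma]
Put $B=U'^2b$, a polynomial in $x'$. We claim that $U'$ does not divide $B$. The polynomial $B$ depends only on the Gram matrix of $\tilde p_\perp$, which is generic. If $U'$ divided $B$, it would do so for every value of that matrix. Taking $\tilde p_\perp$ to be $\delta$ times a unit vector gives $B=(U'R)^2$. Since $U'$ is irreducible by (A4), $R$ would be a polynomial. Then $U=U'(\ell+R)$ would be reducible, contrary to (A4).

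By~\eqref{zear}, $\mu\circ\zeta=-(UU'+B)/U^2$. The numerator $\ell U'^2+(U'^2R+B)$ has degree one in $\ell$, and its two coefficients are coprime by the claim. So $\zeta^{-1}\{\mu=0\}$ is an irreducible divisor in $\Sigma$. The loops in question form the decomposition group of $\{\mu=0\}$. Its orbits on branches correspond to the valuations of $\C(\Sigma)$ lying over this divisor. For a hard branch the valuation has a centre on $\Sigma$, and that centre dominates $\{\mu=0\}$. It must therefore be the valuation of our irreducible divisor.
\end{proof}

\begin{lem}\label{link}
Some soft branch and some hard branch meet at a fold.
\end{lem}
\begin{proof}[Proof of lemma]
Fix a generic $c$ and use $\kappa=b\tau$ as a coordinate in place of $\tau$. Then~\eqref{zear} reads
\[
\mu=-\kappa(1+\kappa)/b,\qquad z'=-\nabla\varphi'-(\nabla\log U'-\kappa\nabla\log b)+\mu\nabla R .
\]
Let $\kappa$ range over a small complex neighbourhood of the interval $[-1,0]$. For fixed $\kappa$ the map $x'\mapsto z'$ has the form of Lemma~\ref{large} for $G'$, because $\mu\nabla R$ is homogeneous of degree $-2$. As $b$ has degree $2$, we have $\lambda=L'-2\kappa\ne0$.

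Choose a general $x_0$, and a general vector $n$ with $x_0\cdot n=1$. Fix $z'=z_0+wn$, with $w$ small and general. The lemma gives a solution $x'=\hat x/t$, holomorphic in $\kappa$, with $\hat x=x_0+O(w)$ and $t=-w/(L'-2\kappa)+O(w^2)$. Along this curve $z'$ and $c$ are constant, and
\[
\mu=-\frac{w^2}{b(x_0)}\ \frac{\kappa(1+\kappa)}{(L'-2\kappa)^2}\ \big(1+O(w)\big).
\]
The rational function $\kappa(1+\kappa)/(L'-2\kappa)^2$ has degree $2$. Its critical points are $L'/2$ and $\kappa_*=-L'/(2L'+2)$, and $\kappa_*\in(-1,0)$. So it maps a neighbourhood of $[-1,0]$ onto a disc containing $0$, as a double cover with one ramification point.

For small $w$ the same is true of $\mu(\kappa)$. The two points over $\mu=0$ are $\kappa=0$ and $\kappa=-1$. The first is the limit of a soft branch, and the second is the limit of a hard one. The ramification point has $\kappa\ne0$, so it lies in $\Sigma$. It is a fold, since $(z',c,\kappa)$ are local coordinates there.
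\end{proof}

We can now finish the induction. Take an admissible relation for $G$, and fix a generic $c$. For $z'$ in a dense Zariski open set, the relation is defined at $(z',c,\mu)$ for all small $\mu\ne0$, locally uniformly in $z'$. Restricting it to the soft branches gives a relation on the branches for $G'$, which is invariant under continuation in $z'$. Near a fold, $\zeta'$ is a ramified double cover of a ball. This persists under the deformation by a small $\mu\ne0$, and the ramification points of the deformed cover are folds of $\zeta$. So the relation for $G'$ is admissible.

By induction, all the soft branches lie in one class. That class is stable under the loops of Lemma~\ref{hard}, since these preserve the set of soft branches. It contains a hard branch by Lemma~\ref{link}, and hence every hard branch. By Lemma~\ref{dichotomy} it contains all the branches.
\end{proof}

\section{Airy}

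In this section we carry out Steps 2 and 3.

\begin{prop}\label{reductive}
The Galois group of $\bigoplus V_A$, summed over the $2$-connected $A$, is $\prod\GL(r_A)$.
\end{prop}

\begin{proof}
The connections are defined over $\Q(P,s)$, and Galois groups commute with extension of an algebraically closed field of constants. So we may keep $P$ fixed, regard $\hbar=1/s$ as an indeterminate, and take as constants the field $\kk$ of Puiseux series in $\hbar$ over $\C$. After the substitution $x\mapsto-sx$, an element of $M$ gives an integrand $g\,e^{f/\hbar}$, with $g\in\kk[x,1/U]$.

Formal stationary phase at a branch $x^i$, with critical value $f_i$, gives a formal solution
\[
g\mapsto e^{f_i/\hbar}J_i(g),\qquad J_i(g)=\det(\operatorname{Hess}f(x^i))^{-1/2}\big(g(x^i)+O(\hbar)\big),
\]
the last formula being for $g$ independent of $\hbar$. The $J_i$ take values in the field $F$ of Puiseux series in $\hbar$ over $\overline K$. This is a differential field with constants $\kk$. Polynomials separate the points $x^i$, so the $J_i$ are linearly independent. By Proposition~\ref{rank} they give a basis of solutions of $V$.

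\begin{lem}\label{torus}
The Galois group contains the maximal torus of $\prod\GL(r_A)$ which is diagonal in these bases.
\end{lem}
\begin{proof}[Proof of lemma]
The Galois group over $F$ is a subgroup of the Galois group over $\kk(z)$. Over $F$, the Picard--Vessiot field is generated by the exponentials $e^{f_{A,i}/\hbar}$, so the group is diagonal. It is the whole torus unless some non-trivial monomial in the exponentials lies in $F$. Such a monomial has logarithmic gradient $\hbar^{-1}\sum n_{A,i}x^{A,i}$, which is non-zero by Corollary~\ref{linind}. But the logarithmic gradient of an element of $F$ contains no negative powers of $\hbar$.
\end{proof}

Fix a $2$-connected $A$, and drop it from the notation. Since $V$ is irreducible, it is semisimple under the identity component of its Galois group. That component contains the torus, whose weights are distinct. So the irreducible summands are canonical, and they define a partition of the branches. The projector $\epsilon$ onto a summand satisfies $J_i\circ\epsilon=J_i$ or $J_i\circ\epsilon=0$, according as $x^i$ does or does not belong to the corresponding class.

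\begin{lem}\label{airy}
This partition is admissible.
\end{lem}
\begin{proof}[Proof of lemma]
We first control the denominators of $\epsilon$. The closed set of masses where $M$ fails to be a vector bundle is defined over $\C(s)$. It is invariant under $s\mapsto s+1$, which does not change $M$, so it is defined over $\C$. Let $T$ be the complement of a hypersurface over $\C$ containing it. The endomorphisms of $V$ fixed by the identity component form a connection on $T_\kk$ with finite Galois group. They therefore become constant on a finite \'etale Galois cover of $T_\kk$. Such a cover comes from a cover $\widetilde T\to T$ defined over $\C$ \cite[Expos\'e~XIII]{SGA}. Hence
\begin{equation}\label{eps}
\epsilon\ \text{ is an endomorphism of }\ \sO(\widetilde T)\otimes_{\C[z]}M .
\end{equation}
Analytic continuation permutes the projectors, and it permutes the $J_i$ up to sign. So the partition is invariant.

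Now consider a fold. There $f$ has Milnor number $2$. In suitable local coordinates, depending holomorphically on $z$, we have
\[
f=f_0(z)+t_1^3/3-w(z)t_1+t_2^2+\dots+t_N^2
\]
(see~\cite{CFU} for the essential case $N=1$). Because $\Sigma$ is smooth, $dw\ne0$. Moving to a nearby fold, we may choose a small disc transverse to $w=0$ which, apart from its centre, lies in $T$ and in the locus where all the branches are defined. Label the two colliding branches by $\pm$.

Integration by parts reduces a holomorphic amplitude, order by order in $\hbar$, to a combination of $1$ and $t_1$. It follows that
\begin{equation}\label{cfu}
e^{f_\pm/\hbar}J_\pm(g)=e^{f_0/\hbar}\big(\alpha_0(g)\,Y_\pm+\alpha_1(g)\,\hbar Y_\pm'\big).
\end{equation}
Here $Y_\pm(w)$ are the two formal exponential solutions of $\hbar^2Y''=wY$. For $g$ independent of $\hbar$, the $\alpha_j(g)$ are power series in $\hbar$ whose coefficients are holomorphic at $w=0$. Take for $g$ the constant $1$, and then an affine function vanishing at the fold with non-zero $t_1$-derivative. The resulting $2\times2$ matrix of the $\alpha_j$ is invertible at $w=\hbar=0$.

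Choose $m$ divisible by $4$ so that $\widetilde T$ splits over the punctured disc with coordinate $w^{1/m}$. Let $\sR$ be the ring of Puiseux series in $\hbar$ whose coefficients are Laurent series in $w^{1/m}$, \emph{with a common bound on the orders of the poles}. It contains $\kk$, the entries of our matrix and of its inverse, and the restrictions of functions on $\widetilde T$. So some $\sR$-linear combination $g$ of our two amplitudes has $(\alpha_0,\alpha_1)=(1,0)$. By~\eqref{eps}, the coefficients $a_j=\alpha_j(\epsilon g)$ lie in $\sR$.

Suppose that the two branches are in different classes, and let $\epsilon$ be the projector for the class of $+$. Then~\eqref{cfu} gives
\[
a_0Y_++a_1\hbar Y_+'=Y_+,\qquad a_0Y_-+a_1\hbar Y_-'=0 .
\]
The Wronskian of $Y_+$ and $Y_-$ is a non-zero element of $\kk$. Solving for $a_1$, we conclude that $y=Y_+Y_-$ lies in $\sR$. On the other hand $\hbar^2y'''=4wy'+2y$, and up to a constant factor
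\[
y=\sum_{n\ge0}c_n\hbar^{2n}w^{-3n-1/2},\qquad c_0=1,\qquad
c_n=\frac{(3n-\frac52)(3n-\frac32)(3n-\frac12)}{12n}\,c_{n-1}.
\]
No $c_n$ vanishes, so the orders of the poles are unbounded. This is a contradiction.
\end{proof}

By Theorem~\ref{connected} the partition has one class. So the Lie algebra of the Galois group acts irreducibly on $V$. It is spanned by the diagonal matrices and some of the matrix units $E_{ij}$. The set of pairs $(i,j)$ which occur is a transitive relation, and irreducibility forces it to contain all pairs. Thus the Galois group maps onto each $\GL(r_A)$. By Lemma~\ref{torus} it contains a maximal torus of the product, so it contains each root space separately. Hence it is the whole product.
\end{proof}

\section{The computation of $\sG$}

\begin{proof}[Proof of Theorem~\ref{main}]
We use the same letters for connections and for their spaces of horizontal sections. List the $2$-connected sets as $A_1,A_2,\dots$, so that each comes after its proper subsets. Let $\sG_j\subset\bG_j$ be the images of $\sG\subset\bG$ in $\prod_{i\le j}\GL(H_{A_i})$, and put $A=A_j$. The blocks of each $G_{A-e}$ come before $A$. So the kernel of $\bG_j\to\bG_{j-1}$ is contained in
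\[
Q_A=\{g\in\GL(H_A):\ g=1\text{ on }H_A^-\},
\]
a connected group of dimension $r_An_A$. An element of $\bG$ is determined by its components at the $2$-connected sets. By induction on $j$, it therefore suffices to show that the kernel $N_j$ of $\sG_j\to\sG_{j-1}$ is all of $Q_A$.

By Proposition~\ref{reductive}, $\sG_j$ maps onto $\prod_{i\le j}\GL(V_{A_i})$. The kernel is unipotent, since the $H_{A_i}$ are iterated extensions of tensor products of these spaces. The same holds for $j-1$. The image of $N_j$ lies in the last factor, and the quotient of the product by this image is a reductive quotient of $\sG_{j-1}$. Comparing dimensions, we see that $N_j$ maps onto $\GL(V_A)$.

Lift the centre of $\GL(V_A)$ to a one-parameter subgroup of $N_j$. It acts with weight $0$ on $H_A^-$, and with weight $1$ on a complement $W\cong V_A$. Under its adjoint action the Lie algebra $\mathfrak n$ of $N_j$ decomposes as
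\[
\mathfrak n=\End(W)\oplus\mathfrak n_1,\qquad \mathfrak n_1\subset\Hom(W,H_A^-).
\]
Since $\mathfrak n_1$ is stable under bracket with $\End(W)$, it equals $\Hom(W,S)$ for a subspace $S\subset H_A^-$. Because $N_j$ is normal, the subspace $\mathfrak n\cdot H_A=W\oplus S$ is stable under $\sG_j$. It therefore comes from a subconnection of $H_A$ which maps onto $V_A$. Proposition~\ref{top} gives $S=H_A^-$, and so $N_j=Q_A$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{indep}]
Bases of the required form exist, with all $\nu_e\ge1$, because the simple module $M$ is generated by $U^se^{-\varphi}$. By~\eqref{maps} and induction on $A$, every value of every $\sigma_A$ is a polynomial over $K$ in the chosen integrals. By differential Galois theory, the transcendence degree of the field generated by these values is the dimension of the $\sG$-orbit of the family $(\sigma_A)$.

Each $\sigma_A$ is non-zero, since one of its values is a product of tadpoles $\Gamma(1-D/2)z_e^{D/2-1}$. For $A=A_j$, the group $N_j=Q_A$ fixes the earlier $\sigma_{A_i}$. Its Lie algebra is $\Hom(V_A,H_A)$, so it moves $\sigma_A$ in an orbit of dimension $r_A$. The orbit of the family therefore has dimension at least $\sum r_A$, which is the number of chosen integrals.
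\end{proof}

In particular the same integrals, viewed as functions of $(z,P,D)$, are algebraically independent over $\C(z,P,D)$. To see this, specialize a supposed relation to values of $(P,D)$ which are generic over the field of its coefficients.

\section{Special dimensions}\label{special}

The local system $\rho^{-D/2}$ on $X_z$ depends only on $\lambda=e^{-\pi iD}$. For rational $D$, its cohomology is an eigenspace in the cohomology of a cyclic cover of $X_z$.

\begin{prop}
Let $G$ be $2$-connected with generic momenta. For all but finitely many $D\in\C/2\Z$, the space $H^{N-1}(X_z,\rho^{-D/2})$ has dimension $r$, and the Zariski closure of its monodromy group contains $\SL(r)$.
\end{prop}
\begin{proof}
Over a Zariski open set of masses the $X_z$ form a topological fibre bundle. Treating $\lambda$ as a variable, the twisted cohomology groups are local systems of finitely generated $\C[\lambda^{\pm1}]$-modules. After we invert one polynomial in $\lambda$, they are free and commute with specialization. We may assume $r\ge2$.

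Suppose the closure of a subgroup of $\GL(r)$ does not contain $\SL(r)$. Then either the subgroup acts reducibly on $\mathfrak{sl}(r)$, or its image in $\operatorname{PGL}(r)$ is finite. In the second case, by Jordan's theorem, there is an integer $m$ depending only on $r$ such that all the commutators $[g^m,h^m]$ are scalar. Reducibility and this commutator identity are both Zariski closed conditions on $\lambda$. By Theorem~\ref{main} and Proposition~\ref{rank}, both fail for generic $D$. So each holds for only finitely many $\lambda$.
\end{proof}

\appendix
\section{The Symanzik polynomials}\label{app}

Orient the edges of $G$, and realize $P$ by vectors $p_v$ in a complex quadratic space. A \emph{flow} assigns a vector $q_e$ to each edge, with momentum conserved at every vertex. The first Symanzik polynomial is
\[
U=\sum_{T}\prod_{e\notin T}x_e,
\]
summed over spanning trees. It is the determinant of the quadratic form $\sum x_ek_e^2$ on $H_1(G)$. Where $U\ne0$, the function $\sum x_eq_e^2$ has a unique critical point on the space of flows, and $\varphi$ is the critical value. The product $U\varphi$ is the massless second Symanzik polynomial. We have used the following standard facts.
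\begin{enumerate}
\item[(A1)] $U$ and $\varphi$ are homogeneous of degrees $L$ and $1$, and $\varphi$ is linear in $P$.
\item[(A2)] If $e$ is a self-loop then $U$ vanishes on $x_e=0$. Otherwise $U$ and $\varphi$ restrict there to the corresponding functions of $G/e$, the momenta at the ends of $e$ being added.
\item[(A3)] If $G$ has blocks $A_i$, then $U=\prod U_{G_{A_i}}$ and $\varphi=\sum\varphi_{G_{A_i}}$.
\item[(A4)] If $G$ is $2$-connected then $U$ is irreducible. Indeed, $U$ has degree at most one in each variable, so a factorization would split the cycle matroid as a direct sum.
\item[(A5)] For positive masses and Euclidean momenta, the integral~\eqref{I} continues meromorphically in $(\nu,D)$. The continuation is holomorphic wherever $\nu$ is integral and $D$ is irrational~\cite{Sp}.
\end{enumerate}
The identities which make $\sigma$ a solution of $H$ hold for large $\nu$ by integration by parts, and in general by (A5).

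\begin{lem}\label{hessian}
If $G$ is $2$-connected and $P$ is generic, the Hessian of $\varphi$ at a general point has rank $N-1$.
\end{lem}
\begin{proof}
By homogeneity $x$ is in the kernel. The case $N=1$ is then clear, so assume $N\ge2$. The condition is Zariski open and defined over $\Q$. It is therefore enough to check it for $P$ real positive definite and all $x_e>0$. The critical flow $q$ is then a minimum. If $\dot q$ is its derivative in a real direction $\xi$, the second derivative of $\varphi$ in that direction is $-2\sum x_e\dot q_e^2$.

So if $\xi$ is in the kernel, then $\dot q=0$. Differentiating Kirchhoff's law $\sum\pm x_eq_e=0$ around a cycle gives $\sum\pm\xi_eq_e=0$. Since $P$ is nondegenerate, we can apply a linear functional to the vectors $x_eq_e$ so as to obtain the coboundary of any given function on the vertices. Take the indicator function of a vertex. Any two edges $e,e'$ at that vertex lie on a common cycle, and we get $\xi_e/x_e=\xi_{e'}/x_{e'}$. As $G$ is connected, $\xi$ is proportional to $x$.
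\end{proof}

\end{document}
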